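# Learning Converges to Equilibrium in Asymmetric First-Price Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-price auctions with any number of bidders whose values are independent but not identically distributed. We assume bounded densities, together with either a binding reserve price or a mild condition at the lowest value. We prove that the Bayes–Nash equilibrium is the only correlated equilibrium, with a polynomial stability bound. Hence every no-swap-regret dynamic converges to it. So does a simple prior-free gradient algorithm, run independently by the bidders from arbitrary starting points. With a reserve price, its last iterate converges. Finally, for arbitrary independent priors, we compute an ε-equilibrium in time polynomial in the number of bidders and 1/ε.

## 1. Introduction

### 1.1 Previous results

Do bidders who learn in a repeated first-price auction reach its Bayes–Nash equilibrium (BNE)? Feng, Guruganesh, Liaw, Mehta and Sethi [11] proved that they do for two mean-based learners with uniform values, after a long phase of uniformly random bidding. The best results since then are the following.

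- Ahunbay and Bichler [2] treat identical, strictly concave priors and coarse correlated equilibria in which all bidders use the same strategy. For non-concave priors they construct coarse correlated equilibria different from the BNE. So no external regret is not enough in general.
- Bichler, Hierhager and Höhener [4] prove last-iterate convergence of gradient dynamics for identical priors under *symmetric self-play*, where all bidders share one strategy and one update. They leave independent learning open, even for identical priors.
- Bürgermeister et al. [6] solve linear programs for two symmetric bidders. They find numerically that action-wise correlated equilibria, and the outcomes of gradient learning, concentrate at the BNE.

The usual sufficient conditions for convergence, monotonicity and the Minty condition, fail in this game [5]. With fixed values much more is known [3, 9, 10]. I know of no convergence theorem for general non-identical priors, where the equilibrium has no closed form.

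For computation, Chen and Peng [8] give a PTAS for independent priors and discrete bids, whose running time is not polynomial in 1/ε. Wang, Shen and Zuo [18] give a shooting algorithm for discrete values. Filos-Ratsikas et al. [12] give efficient algorithms for identical priors.

### 1.2 Model

There are $n\ge2$ risk-neutral bidders with independent private values $v_i\le 1$ and distribution functions $F_i$. Values and bids are measured from the reserve price, so the lowest bid is $0$. A bidder with $v\le0$ abstains. A *strategy* assigns to each $v\in(0,1]$ a possibly random bid in $[0,v]$. This excludes only weakly dominated behaviour. The highest bidder wins and pays her bid, and ties are broken by a uniformly random priority order.

In the *$\delta$-auction*, with $\delta=1/K$, the bids are $b_k=k\delta$ for $0\le k<K$. We write $\delta=0$ for continuous bids.

Except in Theorem 3, each $F_i$ has a density $f_i\le L$ on $(0,1]$, where $L\ge2$, and one of the following holds.

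- **(R) Binding reserve.** $\kappa:=\prod_iF_i(0)>0$.
- **(S) No reserve.** For all $i$, $F_i(0)=0$ and $F_i>0$ on $(0,1]$. The elasticity $vf_i(v)/F_i(v)$ is at most $L$ on $(0,1]$ and at least $1/L$ on $(0,1/L]$.

Condition (S) holds, for large $L$, for any bounded densities with $f_i(v)\asymp v^{k_i}$ near $0$. In both cases the supports may have gaps and different upper ends.

Let $G_i(b)$ be the probability that bidder $i$ abstains or bids at most $b$. The distance between two profiles is
$$d(\sigma,\sigma')=\sum_i\int_0^1|G_i(b)-G_i'(b)|\,db .$$
For monotone strategies this is $\sum_i\mathbb E|\sigma_i(v_i)-\sigma_i'(v_i)|$. We also apply $d$ directly to tuples of distribution functions.

The letters $C,c,\gamma$ denote positive constants that depend only on $n$, $L$ and, under (R), $\kappa$. They may change from line to line. **Under (R), $C$ and $1/c$ are polynomial in $n,L,1/\kappa$, and all exponents are absolute constants.**

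### 1.3 New results

An *$\varepsilon$-correlated equilibrium* ($\varepsilon$-CE) is a random strategy profile $\sigma$, independent of the values, such that no bidder $i$ gains more than $\varepsilon$ in expectation by replacing $\sigma_i$ with a strategy that depends on $\sigma_i$.

**Theorem 1.** *The continuous auction has a BNE $\sigma^*$, and up to null sets it is the only correlated equilibrium. For every $\delta\ge0$, every $\varepsilon$-CE of the $\delta$-auction satisfies*
$$\mathbb E\,d(\sigma,\sigma^*)\le C(\varepsilon+\delta)^\gamma .$$

Suppose the bidders play $\sigma^1,\dots,\sigma^T$, and each has average swap regret at most $\varepsilon$ with respect to maps from strategies to strategies. Then a uniformly random round is an $\varepsilon$-CE, so $\frac1T\sum_s d(\sigma^s,\sigma^*)\le C(\varepsilon+\delta)^\gamma$. Thus the strategies actually played are near $\sigma^*$ in almost all rounds.

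A much simpler algorithm also works. A *threshold strategy* bids $b_k$ on $(t_k,t_{k+1}]$, where $t_0=0$, $t_K=1$, and $(t_1,\dots,t_{K-1})$ lies in
$$\Theta=\{t:\ b_k\le t_k\le t_{k+1}\ \text{ for }1\le k<K\}.$$
If bid $b_k$ wins with probability $W_k$, the derivative of the payoff in $t_k$ is $f_i(t_k)\,g_k(t,W)$, where
$$g_k(t,W)=(t_k-b_{k-1})W_{k-1}-(t_k-b_k)W_k=\delta W_{k-1}-(t_k-b_k)(W_k-W_{k-1}).$$

In round $s$, values are drawn afresh and bidder $i$ plays $t_i^s$. She observes the minimum bid that would have won and sets $\widehat W_{i,k}^s=\mathbf 1\{b_k\text{ would have won}\}$. She then updates
$$t_i^{s+1}=\operatorname{Proj}_\Theta\Big(t_i^s+\frac{\eta_i}{\sqrt s}\,g(t_i^s,\widehat W_i^s)\Big),\qquad \eta_i\in[1/L,1]. \tag{1}$$
Up to the step sizes and the tie convention, this is the no-regret algorithm of Kumar, Schneider and Sivan [13] for unknown priors. It uses no knowledge of any $F_j$ or of $n$.

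**Theorem 2.** *Let all bidders run (1) from arbitrary starting points, and put $\varepsilon_T=\delta+1/(\delta\sqrt T)$.*

1. *Under (R) or (S), $\ \frac1T\sum_{s\le T}\mathbb E\,d(t^s,\sigma^*)\le C\varepsilon_T^\gamma$.*
2. *Under (R), the last iterate satisfies $\ \mathbb E\,d(t^T,\sigma^*)\le C\varepsilon_T^\gamma$.*
3. *Under (S), suppose each bidder independently withholds her bid in each round with probability $\lambda\in(0,\frac12]$, and still updates. Then $\ \mathbb E\,d(t^T,\sigma^*)\le C\lambda^\gamma+\lambda^{-C}\varepsilon_T^\gamma$.*

For example, $\delta\approx T^{-1/4}$ gives a polynomial rate in $T$.

**Theorem 3.** *Let $F_1,\dots,F_n$ be arbitrary distributions on $[0,1]$, with atoms allowed, given by oracles for their distribution functions. In time $\mathrm{poly}(n,1/\varepsilon)$ one can compute a profile in which no bidder, at any value, gains more than $\varepsilon$ by switching to any real bid. This holds under every tie-breaking rule.*

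## 2. The main inequality

Theorems 1 and 2 follow from one inequality. We give each bidder a direction in which to move her thresholds, depending only on her own strategy. At every profile far from equilibrium, the bidders' total gain from these moves is positive. The direction is a nonlinear reweighting of the displacement towards equilibrium, so this is consistent with the failure of the Minty condition.

The construction has a small parameter $m$. We write $\Lambda$ for any bound of the form $Cm^{-N}$ with a constant exponent $N$. It never depends on $\delta$.

**Proposition 4.** *There are constants $m_0,\nu\in(0,1]$ and $p\ge2$, equal to $\frac12,1,2$ under (R), with the following property. For each $m\in(0,m_0]$ there are nondecreasing $A_i:[0,1]\to[0,1]$ with $A_i\ge F_i$, and functions*
$$\phi_i(b,v)=(A_i(b)-F_i(v))\,\omega_i(b,v),\qquad \omega_i\ge0,$$
*on $[0,1]^2$, such that:*

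*(a) $A_i,\omega_i,\phi_i$ are bounded by $\Lambda$ and are $\Lambda$-Lipschitz. Also, $\phi_i$ is nondecreasing in $b$.*

*(b) Put $\Gamma_i(t_i,W)=\sum_{k=1}^{K-1}\phi_i(b_k,t_{i,k})\,g_k(t_i,W)$. For every $\delta>0$ and every $t\in\Theta^n$, with winning probabilities $W_i=W_i(t)$,*
$$\sum_i\Gamma_i(t_i,W_i)\ \ge\ c\,d(t,A)^p-Cm^\nu-\Lambda\delta .$$

*(c) Under (R), $\ 1\le\omega_i(b,v)\le \big(\kappa\max\{v-b,\ m\kappa/2\}\big)^{-1}$.*

In particular,
$$\phi_i(b,b)\ge0\ge\phi_i(b,1). \tag{2}$$

## 3. Proof of Proposition 4

It suffices to treat priors that are smooth with $f_i>0$ on $(0,1]$. Indeed, our priors are uniform limits of such priors, which satisfy the assumptions with $L$ replaced by $4L^2$:

- Under (R), mollify $F_i$, normalize it at $1$, and mix in a little of the uniform distribution.
- Under (S), mollify $y\mapsto\log F_i(e^y)$ from the left, add a small positive multiple of $y$, and normalize at $y=0$.

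The bounds in (a) are uniform along the sequence, so a subsequence of $(A_i,\omega_i)$ converges uniformly. For fixed $\delta$ and $t$, all assertions pass to the limit.

### 3.1 A reference profile

We solve the classical equilibrium equations backwards from a top bid $\tau\in(0,1)$, as in [14, 15]. For inverse bid functions $\theta_i(b)>b$, put
$$\rho_i=\frac1{\theta_i-b},\qquad R=\frac{\sum_j\rho_j}{n-1},\qquad a_i=R-\rho_i ,$$
so that $\sum_ia_i=R$. The system is
$$\theta_i'=a_i\,\frac{F_i(\theta_i)}{f_i(\theta_i)},\qquad \theta_i(\tau)=1. \tag{3}$$
On $(\tau,1]$ set $\theta_i=1$ and $\rho_i=a_i=R=0$. Define
$$A_i=F_i(\theta_i),\qquad Q=\prod_jA_j,\qquad B_i=Q/A_i .$$
The logarithmic derivatives of $A_i,Q,B_i$ are $a_i,R,\rho_i$ respectively. Let $\mu=\frac m2\prod_jF_j(m)$.

**Lemma 5.** *For each $m\in(0,\frac12]$ there is $\tau$ such that (3) has a solution on $[0,\tau]$ with all $a_i>0$ and $\min_i\theta_i(0)=m$. Moreover:*

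*(i) For $v\in[0,1]$, the function $b\mapsto(v-b)B_i(b)$ increases while $\theta_i(b)<v$ and is nonincreasing afterwards.*

*(ii) On $[0,\tau]$ we have $(\theta_i-b)B_i\ge2\mu$ and $Q\ge 2\mu$.*

*Proof.* We have $\rho_j'=\rho_j^2(1-\theta_j')$ and $\sum_j\rho_j^2=(n-1)R^2-\sum_j\rho_ja_j$. So wherever all $a_j\ge0$,
$$a_i'\le a_i\Big(R+\rho_i+\rho_i^2\frac{F_i(\theta_i)}{f_i(\theta_i)}\Big)-\frac{R\min_j\rho_j}{n-1}. \tag{4}$$
All $a_i$ are positive at $\tau$. At the largest $b<\tau$ where some $a_i$ vanished, (4) would give $a_i'<0$. This is impossible, since $a_i>0$ to the right. So all $a_i>0$ for as long as the solution exists.

Let $\mathcal T$ be the set of $\tau$ for which the solution exists on $[0,\tau]$. For $\tau\in\mathcal T$, the derivative of $(v-b)B_i$ is $B_i\rho_i(v-\theta_i)$ below $\tau$ and $-1$ above $\tau$. This gives (i). If also $\min_j\theta_j(0)\ge m$, then $Q\ge\prod_jF_j(m)$. By (i) with $v=\theta_i(b)$,
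$$(\theta_i(b)-b)B_i(b)\ge\theta_i(b)B_i(0)\ge2\mu ,$$
which gives (ii).

The set $\mathcal T$ is open and contains a maximal interval $(0,\tau^*)$. On this interval $\min_i\theta_i(0)$ is continuous in $\tau$, and it tends to $1$ as $\tau\to0$. Suppose it never equals $m$. Then (ii) confines all these solutions to the compact set $\{b\ge0,\ b+2\mu\le\theta_i\le1\}$. Hence $\tau^*<1$ and $\tau^*\in\mathcal T$, contradicting maximality. ∎

Under (R), $\mu\ge m\kappa/2$. Under (S), the elasticity bounds give
$$(u/v)^L\le F_i(u)/F_i(v)\le(Lu/v)^{1/L}\qquad(0<u\le v\le1), \tag{5}$$
and in particular $F_i(u)\ge u^L$. So $1/\mu\le\Lambda$ in both cases. By (ii), $a_i,\rho_i\le R\le1/\mu$.

The next lemma is needed only when there is no reserve.

**Lemma 6.** *Under (S) there is a constant $b^*\in(0,\frac12]$ such that, for $m\le b^*$, we have $2b^*<\tau$, and on $[m,b^*]$*
$$\theta_i\le Cb,\qquad \rho_i\ge c/b,\qquad a_i\ge c/b .$$

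*Proof.* Compare the bids $b\le\tau$ and $\theta_i/2$ for the value $\theta_i=\theta_i(b)$. By Lemma 5(i), $A_j\ge F_j$, and (5),
$$(\theta_i-b)\prod_{j\ne i}F_j(\theta_j)\ \ge\ \frac{\theta_i}2\prod_{j\ne i}F_j(\theta_i/2)\ \ge\ c\,\theta_i\prod_{j\ne i}F_j(\theta_i). \tag{6}$$
Take $i$ with the largest $\theta_i$. Then every ratio $F_j(\theta_j)/F_j(\theta_i)$ is at most $1$, so by (6) each is at least $c$. By (5), all the $\theta_j$ are within constant factors of each other. Now (6), for arbitrary $i$, gives $\theta_i-b\ge c\theta_i$. So $R$ and all $\rho_i$ are within constant factors of $1/\theta_1$.

Choose $k$ with $\theta_k(0)=m$. While $\theta_k\le1/L$ we have $\theta_k'\le LR\theta_k\le C$. Hence $\theta_k(b)\le m+Cb$ as long as the right side is at most $1/L$. Since $\theta_k(\tau)=1$, a small constant $b^*$ satisfies $2b^*<\tau$, and $b\le\theta_i\le Cb\le1/L$ on $[m,2b^*]$ for all $i$. This gives the first two bounds.

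On $[m,2b^*]$, inequality (4) now reads $a_i'\le Ca_i/b-c/b^2$, that is, $(b^{-C}a_i)'\le-c\,b^{-C-2}$. Integrate over $[b,2b]$ and use $a_i(2b)>0$ to get the third bound. ∎

### 3.2 The directions

Define a weight $w$ as follows. Under (R) let $w\equiv1$. Under (S) let $m_0=b^*$ and
$$w(b)=\big(\min\{\max\{b,m\},b^*\}/b^*\big)^\nu ,$$
with a small constant $\nu>0$. Then $w'/w=\nu/b$ on $(m,b^*)$ and $w'=0$ elsewhere. By Lemma 6 we may take $\nu$ so small that every $w/A_i$ is nonincreasing. Put
$$\chi=\frac wQ,\qquad \alpha_i=\frac w{B_i},\qquad \psi_i(b,v)=\alpha_i(b)-\chi(b)F_i(v),\qquad r_i(b,v)=\frac{B_i(b)}{\max\{(v-b)B_i(b),\mu\}} .$$
Set $\omega_i=\chi r_i$, so that
$$\phi_i=\psi_ir_i=\frac{w(b)\,\big(1-F_i(v)/A_i(b)\big)}{\max\{(v-b)B_i(b),\ \mu\}} .$$
The bounds in (a) and (c) follow from $2\mu\le Q\le B_i\le1$, $R\le1/\mu$, $w'\le1/m$, and, under (R), $Q\ge\kappa$.

To check monotonicity in $b$, fix $v$ and use Lemma 5(i).

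- Where $\theta_i(b)\ge v$, the numerator is nonnegative and nondecreasing, and the denominator is nonincreasing.
- Where $\theta_i(b)<v$, the numerator is $-(w/A_i)(F_i(v)-A_i)\le0$. Its absolute value is nonincreasing, and the denominator is nondecreasing.

This proves (a) and (c).

We record three facts, valid for $b\le v\le1$. First,
$$\psi_ir_i\,(v-b)\le\psi_i . \tag{7}$$
Indeed $r_i(v-b)\le1$. If $\psi_i<0$, then $v>\theta_i$, and equality holds by Lemma 5(ii).

Second, for $b<\tau$, the difference $r_i-\rho_i$ has the sign of $\theta_i-v$, and
$$|r_i-\rho_i|\ge\rho_i\,\frac{|v-\theta_i|}{\max\{v,\theta_i\}}. \tag{8}$$
If $r_i=1/(v-b)$, the left side equals $\rho_i|v-\theta_i|/(v-b)$. Otherwise $v<\theta_i$ and $r_i=B_i/\mu\ge2\rho_i$.

Third, for all $b\ne\tau$,
$$\psi_i\,(r_i-\rho_i)\ \ge\ \frac wL\,\big(A_i(b)-F_i(v)\big)^2 . \tag{9}$$
Here we use $\psi_i=\chi\,(A_i-F_i(v))$ and $\chi\ge w$. For $b<\tau$, (8) gives $|r_i-\rho_i|\ge|v-\theta_i|\ge|A_i-F_i(v)|/L$. For $b>\tau$, we have $\psi_i\ge0$ and $r_i-\rho_i=r_i\ge1$.

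### 3.3 Summing over bidders

Fix $t\in\Theta^n$. Put
$$q_{i,k}=F_i(t_{i,k}),\qquad H_{i,k}=\prod_{j\ne i}q_{j,k},\qquad P_k=\prod_jq_{j,k},$$
and write $\Delta x_k=x_k-x_{k-1}$. We use only two properties of the auction:
$$H_{i,k-1}\le W_{i,k-1}\le H_{i,k},\qquad \sum_iW_{i,k-1}\,\Delta q_{i,k}=\Delta P_k . \tag{10}$$
Both sides of the equality are the probability that the winning bid is $b_{k-1}$. It holds however likely ties are.

A subscript $k$ on $\psi_i,\phi_i,\alpha_i,\chi$ means evaluation at $b=b_k$ and $v=t_{i,k}$. By (7),
$$\phi_{i,k}\,g_k\ge\delta\phi_{i,k}W_{i,k-1}-\psi_{i,k}\Delta W_{i,k}.$$
Sum by parts, using $\psi_{i,K}=\phi_{i,K}=0$:
$$\Gamma_i\ge\psi_{i,0}W_{i,0}+\sum_{k=1}^KW_{i,k-1}\big(\Delta\psi_{i,k}+\delta\phi_{i,k}\big).$$
Now expand
$$\Delta\psi_{i,k}=\Delta\alpha_{i,k}-q_{i,k}\Delta\chi_k-\chi_{k-1}\Delta q_{i,k}.$$
By (10), the last terms, summed over all $i$ and $k$, contribute exactly
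$$-\sum_k\chi_{k-1}\Delta P_k=\chi_0P_0-1+\sum_kP_k\Delta\chi_k .$$
The remaining factor $\Delta\alpha_{i,k}-q_{i,k}\Delta\chi_k+\delta\phi_{i,k}$ is at most $\Lambda\delta$ in absolute value. Also $\sum_k|H_{i,k}-W_{i,k-1}|\le1$ by (10). So in these terms we may replace $W_{i,k-1}$ by $H_{i,k}$ at a total cost $\Lambda\delta$.

For $b\in[b_{k-1},b_k)$ put $v_i(b)=t_{i,k}\ge b$. Then $G_i(b)=F_i(v_i(b))$. Let $H_i=\prod_{j\ne i}G_j$ and $P=\prod_jG_j$, and evaluate $\psi_i,r_i$ at $(b,v_i(b))$. Since $\phi_i$ is $\Lambda$-Lipschitz, we obtain
$$\sum_i\Gamma_i\ge\int_0^1\Big[\sum_iH_i(\alpha_i'+\psi_ir_i)-(n-1)P\chi'\Big]db+\sum_i\psi_{i,0}W_{i,0}+\chi_0P_0-1-\Lambda\delta .$$

Next we identify the integrand. We have
$$\alpha_i'=-\rho_i\alpha_i+\frac{w'}{B_i},\qquad (n-1)\chi'=-\chi\sum_i\rho_i+(n-1)\frac{w'}Q,\qquad H_i\alpha_i-\chi P=H_i\psi_i .$$
So the integrand equals $D+w'J(x)$, where $x_i=G_i/A_i$ and
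$$D=\sum_iH_i\psi_i(r_i-\rho_i),\qquad J(x)=\sum_i\prod_{j\ne i}x_j-(n-1)\prod_jx_j .$$
By (9), every term of $D$ is nonnegative.

Let $x_i^0=F_i(0)/A_i(0)\in[0,1]$. Since $\psi_{i,0}\ge0$ and $W_{i,0}\ge H_{i,0}$, we have $\sum_i\psi_{i,0}W_{i,0}+\chi_0P_0\ge w(0)J(x^0)$. Finally, $1=w(0)+\int w'$. Altogether,
$$\boxed{\ \sum_i\Gamma_i\ \ge\ \int_0^1\big[D-w'\,(1-J(x))\big]\,db\ -\ w(0)\big(1-J(x^0)\big)\ -\ \Lambda\delta .\ } \tag{11}$$

### 3.4 The error terms

For $x\in[0,1]^n$, the number $1-J(x)$ is the probability that at least two of $n$ independent events, with probabilities $1-x_i$, occur. Splitting according to the first two events that occur gives the polynomial identity
$$1-J(x)=\sum_{i<j}(1-x_i)(1-x_j)\prod_{k<j,\ k\ne i}x_k . \tag{12}$$

**Case (R).** Here $w'=0$ and $H_i\ge\kappa$. By (9) and Cauchy–Schwarz, $\int D\ge\kappa\,d(t,A)^2/(nL)$.

At $b=0$, for $i\ne j$,
$$\rho_i+\rho_j=2R-a_i-a_j\ge R\ge\max_k\rho_k=1/m .$$
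So $\theta_i(0)\le2m$ for all but at most one $i$, and for these $i$ we have $1-x_i^0\le2Lm/\kappa$. A union bound gives $1-J(x^0)\le2nLm/\kappa$. This proves (b).

**Case (S).** The boundary term in (11) is at least $-w(0)\ge-Cm^\nu$. We show that $w'(1-J)\le D/2$. Only $b\in(m,b^*)$ needs checking. Put
$$X=\prod_j\max\{1,x_j\},\qquad z_i=\frac{|1-x_i|}{\max\{1,x_i\}}=1-\min\{x_i,1/x_i\}.$$
By (12), $1-J\le nX\sum_iz_i^2$.

By (5) and Bernoulli's inequality, $z_i\le L|v_i-\theta_i|/\max\{v_i,\theta_i\}$. So (8) and Lemma 6 give $|r_i-\rho_i|\ge cz_i/b$. Also $x_j\ge F_j(b)/F_j(\theta_j)\ge c$, and hence $x_j\ge c\max\{1,x_j\}$. Therefore
$$D=w\sum_i|1-x_i|\,|r_i-\rho_i|\prod_{j\ne i}x_j\ \ge\ \frac{cw}b\,X\sum_iz_i^2 .$$
This $c$ does not depend on $\nu$, and $w'=\nu w/b$. So a small $\nu$ gives $w'(1-J)\le D/2$.

Since $w\ge b$ and $G_j\ge F_j(b)\ge b^L$, inequality (9) gives $D\ge c\,b^{nL}\sum_i(A_i-G_i)^2$ on $[0,1]$. Write $d=d(t,A)$. The range $b\ge d/(2n)$ contributes at least $d/2$ to $d$. By Cauchy–Schwarz on that range, $\int D\ge c\,d^{\,nL+2}$. This proves (b). ∎

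## 4. Proof of Theorem 1

We first show that every $\varepsilon$-CE $\sigma$ of the $\delta$-auction satisfies
$$\mathbb E\,d(\sigma,A)\le C\big(m^\nu+\Lambda(\delta+\varepsilon^{1/4})\big)^{1/p}. \tag{13}$$
Assume for now that $\delta>0$ and $0<\varepsilon\le1$.

Fix $i$ and condition on $\sigma_i$. Let $\overline W_k=\mathbb E[W_{i,k}\mid\sigma_i]$, which is nondecreasing in $k$. Define the best payoff and the loss by
$$U(v)=\max_k\,(v-b_k)\overline W_k,\qquad \ell(v,k)=U(v)-(v-b_k)\overline W_k .$$
For $v>0$, the smallest maximizer $\beta^0(v)$ is nondecreasing in $v$ and never overbids.

**Step 1: sorting.** Replace $\sigma_i$ by the threshold strategy with the same bid distribution, and let $\beta(v)$ be its bid index. Its thresholds can be taken in $\Theta$, because $\sigma_i$ does not overbid. Winning probabilities are unchanged. The payoff against $\overline W$ does not fall, by the rearrangement inequality. Hence
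$$\mathbb E\int_0^1\ell(v,\beta(v))\,dF_i(v)\le\varepsilon .$$

**Step 2: making the loss small at every value.** Let $h=\sqrt\varepsilon$ and $Z_i=\{v\in(0,1]:\ell(v,\beta(v))>h\}$. Then $\zeta=\sum_j\int_{Z_j}dF_j$ satisfies $\mathbb E\zeta\le nh$.

Let $\beta^-(v)$ be the largest $\beta(u)$ with $u\le v$ and $u\notin Z_i$, or $0$ if there is none. Let $\beta^+(v)$ be the smallest $\beta(u)$ with $u\ge v$ and $u\notin Z_i$, or $K-1$ if there is none. Put
$$\tilde\beta=\operatorname{median}(\beta^-,\beta^0,\beta^+).$$
This function is nondecreasing, never overbids, and equals $\beta$ outside $Z_i$. Let $\tilde t_i\in\Theta$ be its thresholds.

We claim that $\ell(v,\tilde\beta(v))\le h$ for all $v\in(0,1]$. If $\tilde\beta(v)>\beta^0(v)$, then $\tilde\beta(v)=\beta(u)$ for some $u\le v$ outside $Z_i$. The advantage of a lower bid over a higher one is nonincreasing in the value, so $\ell(v,\beta(u))\le\ell(u,\beta(u))\le h$. The case $\tilde\beta(v)<\beta^0(v)$ is symmetric.

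**Step 3: a near-best response has small $\Gamma_i$.** Write $t_k=\tilde t_{i,k}$ and $Y_k(v)=\phi_i(b_k,v)\,\ell(v,k)$. We have $g_k(\tilde t_i,\overline W)=\ell(t_k,k)-\ell(t_k,k-1)$. Since $\ell\ge0$ and $\phi_i$ is nondecreasing in $b$,
$$\Gamma_i(\tilde t_i,\overline W)\le\sum_{k=1}^{K-1}\big(Y_k(t_k)-Y_{k-1}(t_k)\big)=Y_{K-1}(1)-Y_0(0)-\sum_{k=0}^{K-1}\int_{t_k}^{t_{k+1}}Y_k'(v)\,dv .$$
By (2), $Y_{K-1}(1)\le0\le Y_0(0)$. On $(t_k,t_{k+1})$ we have $|Y_k'|\le\Lambda\,(h+|U'(v)-\overline W_k|)$.

The function $U$ is convex on $\mathbb R$, with slopes in $[0,1]$. For $v\in(t_k,t_{k+1})$ and $y>0$ we have $U(v\pm y)\ge U(v)-h\pm y\overline W_k$. Therefore, almost everywhere,
$$|U'(v)-\overline W_k|\le U'(v+y)-U'(v-y)+h/y .$$
The right side has integral at most $2y+h/y$ over $[0,1]$. Taking $y=\sqrt h$ gives $\Gamma_i(\tilde t_i,\overline W)\le\Lambda\varepsilon^{1/4}$.

**Step 4: applying the main inequality.** The map $W\mapsto\Gamma_i(\tilde t_i,W)$ is linear, and $\tilde t_i$ is a function of $\sigma_i$. So $\mathbb E\,\Gamma_i(\tilde t_i,W_i(\sigma))\le\Lambda\varepsilon^{1/4}$.

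The sequence $\phi_i(b_k,t_k)(t_k-b_k)$ has size and total variation at most $\Lambda$, because $(b_k,t_k)$ is a monotone path in the unit square. Summation by parts therefore gives $|\Gamma_i(\tilde t_i,W)|\le\Lambda\|W\|_\infty$ for every vector $W$.

Both $\|W_i(\tilde t)-W_i(\sigma)\|_\infty$ and $d(\sigma,\tilde t)$ are at most $\zeta$. Hence $\mathbb E\sum_i\Gamma_i(\tilde t_i,W_i(\tilde t))\le\Lambda\varepsilon^{1/4}$. Proposition 4(b) and Jensen's inequality now give (13). The case $\varepsilon=0$ follows by letting $\varepsilon\to0$.

**Step 5: continuous bids.** Given an $\varepsilon$-CE with continuous bids, round all bids down to the $\delta$-grid. For each fixed bid vector, the allocation is unchanged once $\delta$ is small. So payoffs converge as $\delta\to0$, by dominated convergence.

A deviation to $b_k$ in the rounded game earns at most $\delta$ more than the deviation to $\min\{b_k+\delta,v\}$ in the original game. Thus the rounded profile is an $(\varepsilon+o(1))$-CE. Letting $\delta\to0$ proves (13) for $\delta=0$.

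**Step 6: conclusion.** By Reny and Zamir [17], a first-price auction with a reserve price, an option to abstain, and independent, bounded, atomless private values has a monotone pure BNE $\sigma^*$. To apply this, spread the mass $F_i(0)$ uniformly over $[-1,0]$.

We check that $\sigma^*$ consists of strategies in our sense, up to null sets. In equilibrium the winner almost surely pays at most her value. For $b>0$, and for $b=0$ under (R), all values lie below $b$ with positive probability. So a bidder with value below $b$ almost surely abstains or bids below $b$. Thus nobody overbids. It follows that every positive bid wins with positive probability, so positive values do not abstain.

Now (13) applies to $\sigma^*$ and gives
$$d(\sigma^*,A)\le Cm^{\nu/p}. \tag{14}$$
Combine (13) and (14), taking $m$ to be the smaller of $m_0$ and a small positive power of $\varepsilon+\delta$. This proves the stated bound.

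When $\varepsilon=\delta=0$, letting $m\to0$ shows that $\sigma$ almost surely has the bid distributions of $\sigma^*$. Each $\sigma_i$ is then almost surely a best response to $\sigma^*_{-i}$. Positive values earn positive payoff, so by single crossing every best response is monotone. A monotone strategy is determined almost everywhere by its bid distribution. Hence $\sigma=\sigma^*$. ∎

## 5. Proof of Theorem 2

The directions $\phi_i$ form a gradient field that points into $\Theta$. Projected gradient ascent has no regret against such fields, an idea developed by Ahunbay [1]. We include the short argument.

Choose $\vartheta_{i,k}\in[b_k,1]$ with $F_i(\vartheta_{i,k})=A_i(b_k)$, and define
$$V_i(t)=\delta\sum_{k=1}^{K-1}\int_{t_k}^{\vartheta_{i,k}}\phi_i(b_k,v)\,dv .$$
Then $0\le V_i\le\Lambda$ and $\nabla V_i=-\delta\,\Phi$, where $\Phi(t)=(\phi_i(b_k,t_k))_k$ is $\Lambda$-Lipschitz in the Euclidean norm.

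The vector $\Phi(t)$ lies in the tangent cone of $\Theta$ at $t$. For the constraints $t_k\ge b_k$ and $t_{K-1}\le1$ this is (2). For the constraints $t_k\le t_{k+1}$ it is the monotonicity of $\phi_i$ in $b$.

Consider one step $t^+=\operatorname{Proj}_\Theta(t+\eta\hat g)$, where $\hat g=g(t,\widehat W)$. We have $\|\hat g\|^2\le K\delta^2+1\le2$. Write $t^+=t+\eta\hat g-z$, with $z$ in the normal cone at $t^+$. Both $\|z\|$ and $\|t^+-t\|$ are at most $\sqrt2\,\eta$, and $\langle\Phi(t^+),z\rangle\le0$. So $\langle\Phi(t),z\rangle\le\Lambda\eta^2$, and Taylor's formula gives
$$V_i(t^+)\le V_i(t)-\delta\eta\,\Gamma_i(t,\widehat W)+\Lambda\delta\eta^2 .$$

Let $V=\sum_iV_i/\eta_i$ and $y_s=\mathbb E\,V(t^s)$. Given the past, $\widehat W_i^s$ has mean $W_i(t^s)$. By Proposition 4(b),
$$y_{s+1}\le y_s-\frac\delta{\sqrt s}\Big(c\,\mathbb E\,d(t^s,A)^p-Cm^\nu-\Lambda\delta-\frac\Lambda{\sqrt s}\Big). \tag{15}$$
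We may assume $\varepsilon_T\le1$, since $d\le n$.

**Part 1.** Multiply (15) by $\sqrt s/\delta$ and sum over $s\le T$. Since $0\le y_s\le\Lambda$, we have $\sum_{s\le T}\sqrt s\,(y_s-y_{s+1})\le\Lambda\sqrt T$. Therefore
$$\frac1T\sum_{s\le T}\mathbb E\,d(t^s,A)^p\le Cm^\nu+\Lambda\varepsilon_T .$$
Apply Jensen's inequality and (14). Then take $m$ to be the smaller of $m_0$ and a small power of $\varepsilon_T$.

**Part 2.** Under (R), the potential is comparable to the distance. Let $M=\log(2/m)$ and $e_{i,k}=|F_i(t_{i,k})-A_i(b_k)|$. By Proposition 4(c) and $f_i\le L$,
$$\frac{e_{i,k}^2}{2L}\le\int_{t_{i,k}}^{\vartheta_{i,k}}\phi_i(b_k,v)\,dv\le CMe_{i,k}.$$
Since each $A_i$ is monotone, $\delta\sum_{i,k}e_{i,k}$ is within $n\delta$ of $d=d(t,A)$. Hence
$$c\,(d-n\delta)_+^2\le V(t)\le CM(d+n\delta). \tag{16}$$

For $T/2\le s<T$, inequalities (15) and (16), with $p=2$, give
$$y_{s+1}\le y_s-\frac\delta{\sqrt s}\Big(\frac{c\,y_s^2}{M^2}-e\Big),\qquad e=Cm+\Lambda\varepsilon_T .$$
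The steps $\delta/\sqrt s$ in this window sum to at least $1/(3\varepsilon_T)$. Enlarge $\Lambda$ in the definition of $e$ so that $e/(3\varepsilon_T)>\max V$. Let $\bar y=M\sqrt{2e/c}$.

Whenever $y_s\ge\bar y$, the sequence falls by at least $e\delta/\sqrt s$. This cannot happen throughout the window, because $y_s\ge0$. Whenever $y_s<\bar y$, we have $y_{s+1}\le\bar y+e$. Consequently $y_T\le\bar y+e$.

By (14) and (16),
$$\mathbb E\,d(t^T,\sigma^*)\le n\delta+C\sqrt{M\sqrt e+e}+C\sqrt m .$$
Choose $m$ as in Part 1.

**Part 3.** The dynamics are exactly those for the priors $\lambda+(1-\lambda)F_i$, which satisfy (R) with $\kappa=\lambda^n$. Let $\sigma^\lambda$ be the equilibrium for these priors. Distances under the two priors differ by the factor $1-\lambda$. The constant in Part 2 is polynomial in $1/\kappa$, so $\mathbb E\,d(t^T,\sigma^\lambda)\le\lambda^{-C}\varepsilon_T^\gamma$.

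Withholding changes every winning probability by at most $n\lambda$. So $\sigma^\lambda$ is a $2n\lambda$-CE of the original auction, and Theorem 1 gives $d(\sigma^\lambda,\sigma^*)\le C\lambda^\gamma$. ∎

## 6. Proof of Theorem 3

This section is independent of the others. We take logarithms of payoffs and weight each quantile $q$ by $dq/q$. The interaction between any two bidders then becomes constant-sum. A simpler rescaling is known for two-bidder all-pay auctions; see [16].

Take $\delta=1/\lceil8/\varepsilon\rceil$ and $\lambda=\varepsilon/(8n)$. Mix each $F_i$ with the uniform distribution, giving the latter weight $\lambda$. This changes all gains from deviating by at most $2n\lambda$. Values at most $b_2$ will bid $0$, and they can gain at most $2\delta$ by deviating.

**An auxiliary game.** For $2\le l<K$, create an agent $(i,l)$ for bidder $i$'s values in $(b_l,b_{l+1}]$. Give it the weight
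$$\xi_{i,l}=\log\frac{F_i(b_{l+1})}{F_i(b_l)}>0 .$$
It chooses a random action $k_{i,l}\in\{1,\dots,l-1\}$. Its payoff from action $k$ is
$$\pi_{i,l}(k)=\log(b_l-b_k)-\sum_{j\ne i}\sum_{l'}\xi_{j,l'}\Big(\Pr[k_{j,l'}>k]+\tfrac12\Pr[k_{j,l'}=k]\Big).$$
Consider the weighted total payoff $\sum_{i,l}\xi_{i,l}\,\mathbb E\,\pi_{i,l}(k_{i,l})$. Each pair of agents belonging to different bidders contributes the constant $-\xi_{i,l}\xi_{j,l'}$. So the total is affine in the mixed strategies. Therefore minimizing
$$\sum_{i,l}\xi_{i,l}\Big(\max_k\pi_{i,l}(k)-\mathbb E\,\pi_{i,l}(k_{i,l})\Big)$$
is a linear program with $O(n/\varepsilon^2)$ variables, as for zero-sum polymatrix games [7]. By Nash's theorem its value is $0$. Solving it gives a Nash equilibrium of the auxiliary game.

**Back to the auction.** For $k\ge1$ put
$$q_{i,k}=\exp\Big(-\sum_l\xi_{i,l}\Pr[k_{i,l}\ge k]\Big),\qquad H_{i,k}=\prod_{j\ne i}q_{j,k}.$$
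Then $q_{i,1}=F_i(b_2)$, and
$$\exp\pi_{i,l}(k)=(b_l-b_k)\sqrt{H_{i,k}H_{i,k+1}} .$$
A bidder with value in $(b_l,b_{l+1}]$ draws $q$ uniformly from $(F_i(b_l),F_i(b_{l+1})]$ and bids $b_k$ if $q\in(q_{i,k},q_{i,k+1}]$. Thus bidder $i$ bids below $b_k$ with probability $q_{i,k}$.

The function $\log(b_l-b_k)$ has strictly increasing differences in $(l,k)$. So for $l<l'$, every action used by $(i,l)$ is at most every action used by $(i,l')$. On the scale $\log q$, the cell of $(i,l)$ is an interval of length $\xi_{i,l}$. By this ordering, the part of it assigned to $b_k$ has length $\xi_{i,l}\Pr[k_{i,l}=k]$. Hence each cell uses only bids that maximize $\pi_{i,l}$.

**Gains from deviating.** Drop the index $i$. Let $v=b_l$ and $u=\max_k\exp\pi_{l}(k)$, and let $k$ be a maximizer. The true payoff of $b_k$ is at least $(v-b_k)H_k$, under any tie-breaking rule. We claim that this is at least $u-\delta$.

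If $k=l-1$, then $u\le\delta$ and the claim is clear. Otherwise, comparing $k$ with $k+1$ gives
$$(v-b_k)\sqrt{H_kH_{k+1}}\ge(v-b_{k+1})\sqrt{H_{k+1}H_{k+2}}\ge(v-b_{k+1})H_{k+1}.$$
Multiplying by $\sqrt{H_k/H_{k+1}}$, we get
$$(v-b_k)H_k\ge(v-b_{k+1})\sqrt{H_kH_{k+1}}\ge u-\delta .$$

On the other hand, a real bid in $[b_{j-1},b_j)$ wins with probability at most $H_j$. It earns at most $(v-b_j)H_j+\delta\le u+\delta$ if $j<l$, and at most $\delta$ otherwise. The true value exceeds $b_l$ by at most $\delta$. So every deviation gains at most $3\delta+2n\lambda\le5\varepsilon/8$.

**Precision.** Round the logarithms and the weights to $O(\log(n/\varepsilon))$ bits, and solve the resulting rational program exactly. The increasing differences have size at least $\log(1+\delta^2)$, so they survive rounding. Rounding the weights amounts to changing the priors slightly in total variation. Rounding the logarithms changes the optimality inequalities by a factor close to $1$. With enough bits, these errors and the rounding of the output probabilities total less than $3\varepsilon/8$. ∎

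## 7. What is not covered

Theorem 1 concerns swaps between whole strategies. It does not cover the weaker guarantee obtained from a separate no-swap-regret learner at each value. Theorem 2 concerns gradient ascent on thresholds, and does not decide whether mean-based algorithms such as Hedge converge for these priors. Theorem 3 uses a fine grid of its own choosing, so it does not settle the complexity of the problem for a prescribed coarse bid set. The exponents have not been optimized.
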